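\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,framed}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\polylog}{polylog}

\title{Fully Dynamic Matching in $\Delta^{1/(k+1)}$ Update Time:\\ A Deterministic Trade-Off, Tight for Sequential Access}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Behnezhad, Łącki, and Mirrokni [SODA 2020] maintain a $(2-2^{-O(1/\eps)})$-approximate matching in $O(\Delta^\eps+\polylog n)$ time per update, where $\Delta$ is the maximum degree. Their algorithm is randomized. We ask which approximation factor is the right one for a given exponent of $\Delta$.

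For each $k\ge1$ we define a constant $\lambda_k$ and give a deterministic algorithm that maintains a $(\lambda_k+\eps)$-approximate matching of a general graph in worst-case update time $O(\Delta^{1/(k+1)}\log^2 n)$. We prove that $\lambda_1=3/2$, $\lambda_2=1+1/\sqrt3<1.578$, and $\lambda_k=2-\Theta(k^{-2/3})$. For update time $\widetilde O(\Delta^{1/3})$, the previous factor was about $1.642$ and needed randomization [Behnezhad and Khanna, SODA 2022].

Our algorithm needs only sequential access to the edges. Among algorithms with this property, the trade-off is exactly optimal over the whole range: with update time $\Delta^x\polylog n$ and $\frac1{k+1}\le x<\frac1k$, no factor below $\lambda_k$ is possible.
\end{abstract}

\section{Introduction}

In the fully dynamic matching problem, a graph changes by edge insertions and deletions, and we must keep a large matching at all times. A maximal matching, and hence a 2-approximation, can be maintained in polylogarithmic time per update \cite{BGS}. Onak and Rubinfeld \cite{OR} asked whether a smaller constant is possible in such time. The answer is positive if only the \emph{size} of the matching is wanted \cite{Beh,BKSW}. For the matching itself, the known algorithms trade approximation against polynomial update time. This raises a quantitative question:

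\begin{quote}
\emph{What is the best approximation factor achievable in $\Delta^x\polylog n$ update time?}
\end{quote}

Gupta and Peng \cite{GP} obtain $1+\eps$ for $x=1$. Bernstein and Stein \cite{BS15,BS16} obtain $3/2+\eps$ for $x=1/2$; see \cite{GSSU,Kiss} for worst-case bounds in general graphs. For every $x>0$, Behnezhad, Łącki, and Mirrokni \cite{BLM} obtain $2-2^{-O(1/x)}$, following a result on fractional bipartite matchings \cite{BHN} that was later made integral \cite{Wajc,BK21}. Behnezhad and Khanna \cite{BK22} treat all exponents $x=1/(k+1)$ through hierarchical edge-degree constrained subgraphs (HEDCS). For $x=1/3$ their factor is about $1.642$, or $1.634$ in bipartite graphs. Both \cite{BLM} and \cite{BK22} assume an oblivious adversary. A separate line of work obtains $1+\eps$ in time governed by the density of ordered Ruzsa--Szemerédi graphs \cite{BG,AKK}.

We express our results through constants $\lambda_k$, given in Definition~\ref{def:cert}. Each is the best constant in a maximal inequality for $k$-step martingales.

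\begin{framed}
\begin{theorem}\label{thm:main}
For all constants $k\ge1$ and $\eps>0$, there is a deterministic fully dynamic algorithm that maintains a $(\lambda_k+\eps)$-approximate maximum matching of a general graph in worst-case update time $O(\Delta^{1/(k+1)}\log^2n)$.
\end{theorem}
\begin{theorem}\label{thm:values}
We have $\lambda_1=3/2$, $\lambda_2=1+1/\sqrt3$, and $\lambda_k=2-\Theta(k^{-2/3})$.
\end{theorem}
\end{framed}

At the update time $O(\Delta^x+\polylog n)$ of \cite{BLM}, the gain over 2 thus grows from $2^{-O(1/x)}$ to $\Omega(x^{2/3})$, and no assumption on the adversary is needed. One may also replace $\Delta$ by a bound on the arboricity, and hence by $\sqrt m$ for graphs that never exceed $m$ edges.\footnote{In a graph of arboricity at most $a$, let each vertex mark $\Theta(a/\eps)$ arbitrary incident edges, or all of them if it has fewer. The edges marked twice contain a $(1+\eps)$-approximate matching \cite{Sol}. This subgraph can be maintained with $O(1)$ changes per update.}

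The constants $\lambda_k$ are optimal for a broad class of algorithms. A \emph{tape algorithm} has unlimited memory and free computation, but keeps the edges as indivisible records on tapes with $\polylog n$ heads, and pays for moving the heads (see Section~\ref{sec:lower}).

\begin{framed}
\begin{theorem}\label{thm:lower}
Let $\frac1{k+1}\le x<\frac1k$. The infimum of the approximation factors of tape algorithms with update time $\Delta^x\polylog n$ is exactly $\lambda_k$. The lower bound holds even for bipartite graphs, amortized time, and randomized algorithms against an oblivious adversary.
\end{theorem}
\end{framed}

The same proof shows that the factor of \cite{BK22} is at least $\lambda_k$ for every $k$.

Our results have two limits. Theorem~\ref{thm:lower} does not cover random access, so it does not settle the question of Onak and Rubinfeld. Also, the constant hidden in Theorem~\ref{thm:main} grows like a tower in $k$, so we keep $k$ and $\eps$ fixed.

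\section{Our Techniques}

We use $k$ levels of sparsifiers that are rebuilt at geometrically spaced rates, as in \cite{BK22}. Level $r$ receives the output of level $r+1$ together with the recent insertions, and keeps about a $\Delta^{-1/(k+1)}$ fraction of these edges. Level 0 computes a matching. The difficulty is that a level must discard edges before it sees the later updates.

\paragraph{Forecasts.} A discarded edge is harmless if it is covered by the optimal vertex cover of the graph at level 0. Level 1 therefore forecasts, for each vertex, the probability that it will be in this cover. Level 2 forecasts the forecast of level 1, and so on. An edge is discarded only if the forecasts of its endpoints are consistent with the edge being covered for sure.

If the forecasts were accurate, those of each vertex would form a martingale. The vertices whose probability ever reaches $1/2$ would cover all edges, and Doob's maximal inequality would give a factor of 2. The best rule for turning forecasts into a fractional cover gives $\lambda_k$.

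\paragraph{Computing the forecasts.} An adversarial future cannot be predicted. However, the analysis only needs the forecasts to pass one linear test per level. As in calibrated forecasting \cite{FV}, a mixture of forecasts can pass such a test against every future. We find the mixture by online gradient descent \cite{Zin}, using a constant number of scans. The sparsifier consists of the edges that caused gradient steps, and a few others.

Each edge has very little influence on the descent. This lets the sparsifier survive adaptive deletions. It also lets us ignore the edges inside small odd components, so general graphs cost nothing extra.

\paragraph{The constants.} To bound $\lambda_k$ from above, we construct a rule by backward induction. We analyze it by touching a concave sequence with parabolas, in the spirit of the Alexandrov--Bakelman--Pucci estimate.

Our lower bounds build on the work of Assadi, Jiang, and Xiang \cite{AJX1,AJX2} on streaming. The dual of our maximal inequality is a form of their \emph{blueprints}. We expand it into a hard instance as they do, using graphs in the style of \cite{FLNRRS,GKK}. Pairing randomly delayed walks by their maxima is also their idea \cite{AJX2}. We add non-uniform step sizes and conditioning on absorption to obtain the exact order $k^{-2/3}$.

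\section{Preliminaries}

All graphs are on a fixed set $V$ of $n$ vertices and are identified with their edge sets. The dynamic graph starts empty, and $\Delta$ is a known bound on its degrees. We write $\mu(G)$ for the maximum matching size. A matching is $\lambda$-approximate if it has at least $\mu(G)/\lambda$ edges. Running times hide factors that depend on $k$ and $\eps$.

\paragraph{States.} Let $\cS_0=\{0,1\}$. For $r\ge1$, let $\cS_r$ be the set of finitely supported distributions on $\cS_{r-1}$ with rational probabilities. Its elements are the \emph{states of depth $r$}. The \emph{chain} from $s\in\cS_r$ is the random sequence $s_r=s,s_{r-1},\dots,s_0$ in which $s_{j-1}$ is drawn from $s_j$. Let $p(s)=\Pr[s_0=1]$. At each depth, $\bot$ and $\top$ denote the unique states with $p=0$ and $p=1$.

Two bits are \emph{compatible} if at least one of them is 1. Two states of depth $r\ge1$ are compatible if they have a coupling supported on compatible pairs. We then write $s\approx s'$. By induction, $\top$ is compatible with every state of its depth, and $\bot$ only with $\top$.

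\begin{definition}\label{def:cert}
A \emph{certificate of depth $k$ and value $\lambda$} is a map $Y:\cS_0\cup\dots\cup\cS_k\to[0,1]$ such that:
\begin{itemize}
\item[(C1)] $Y(s)+Y(s')\ge1$ whenever $s\approx s'$;
\item[(C2)] for every $r\le k$, the chain from every $s\in\cS_r$ satisfies $\E[\max_{j\le r}Y(s_j)]\le\lambda\,p(s)$.
\end{itemize}
Let $\lambda_k$ be the infimum of the values of such certificates.
\end{definition}

Every certificate has $Y(\bot)=0$, hence $Y(\top)=1$ and $\lambda\ge1$.

\paragraph{Rounding.} Let $Q\subseteq\cS_{r-1}$ be finite with $\bot,\top\in Q$, and let $1/\eta$ be an integer. Distributions $z,z'$ on $Q$ are \emph{$\eta$-compatible} if some coupling gives a compatible pair with probability at least $1-\eta$. Define $\hat z\in\cS_r$ by rounding $(1-\eta)z(t)$ down to a multiple of $\eta/|Q|$ for each $t\ne\top$, and giving the remaining mass to $\top$. The total variation distance between $z$ and $\hat z$ is at most $2\eta$.

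\begin{lemma}\label{lem:round}
If $z,z'$ are $\eta$-compatible, then $\hat z\approx\hat z'$. Otherwise there are $S,S'\subseteq Q$ such that $S\times S'$ has no compatible pair and $z(S)+z'(S')>1+\eta$.
\end{lemma}
\begin{proof}
For the first statement, scale the coupling by $1-\eta$ and add mass $\eta$ at $\top$ on each side. The incompatible mass is at most $\eta$, so we can pair it with the new mass on the opposite side. Moving further mass to $\top$ preserves compatibility. The second statement is the max-flow min-cut theorem.
\end{proof}

\section{A Static Algorithm}

In this section we describe an algorithm that receives snapshots $G_k,\dots,G_0$ of the graph, oldest first, and a bound $N$ on $\mu(G_0)$. We analyze it in Section~\ref{sec:approx} and make it dynamic in Section~\ref{sec:dynamic}. Fix $\eps\in(0,1/4]$.

\paragraph{One level.} The next lemma describes a single level. Think of $\pi_v$ as the mixture of forecasts for $v$, of $q_v$ as what the next level actually produces, and of $\phi_v$ as the test to be passed. For a distribution $q$ we write $\phi(s,q)=\E_{t\sim q}[\phi(s,t)]$.

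\begin{lemma}\label{lem:sparsify}
Let $Q\subseteq\cS_{r-1}$ be finite with $\bot,\top\in Q$, and let $K\ge1$. There are a finite set $Q'\subseteq\cS_r$ of distributions on $Q$ with $\bot,\top\in Q'$, a constant $K'\ge1$, and a deterministic procedure with the following behavior.

Its input is a graph $I$, integers $b,N\ge1$, and functions $\phi_v:Q'\times Q\to[-2,1]$ with $\phi_v(\bot,t)\le\phi_v(\bot,\bot)$ for all $t$. It may report failure, but not if $I$ has matching number at most $N$ after the removal of at most $bN$ edges. Otherwise it returns $H\subseteq I$ and a distribution $\pi_v$ on $Q'$ for each vertex $v$, such that:
\begin{enumerate}
\item $|H|\le K'bN$, and $\pi_v\ne\bot$ for at most $K'N$ vertices.
\item $\pi_u\approx\pi_v$ for every edge $uv\in I\setminus H$.
\item Let $(q_v)$ be any rational distributions on $Q$ with $q_v\ne\bot$ for at most $KN$ vertices, and $q_u\approx q_v$ for all but at most $bN$ edges $uv\in H$. Then
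\[
\sum_{v}\E_{s\sim\pi_v}\big[\phi_v(s,q_v)-\phi_v(s,s)\big]\le\eps N.
\]
\end{enumerate}
If the values of $\phi_v$ are rationals of constant size, available in $O(\log n)$ time, then the running time is $O((|I|+1)\log n)$.
\end{lemma}

\paragraph{All levels.} Set $Q_0=\{0,1\}$ and $K_0=3/\eps$. For $r=1,\dots,k$, obtain $(Q_r,K_r)$ by applying Lemma~\ref{lem:sparsify} to $(Q_{r-1},K_{r-1})$. Let $D\ge2\max_rK_r$ be an integer.

Lemma~\ref{lem:upper} below gives $\lambda_k<2$. Fix a rational $\lambda$ with $\lambda_k<\lambda\le\min\{2,\lambda_k+\eps\}$, and a certificate $Y$ of value $\lambda$. We use $Y$ only on the finite set $\bigcup_rQ_r$. There (C1) and (C2) form a rational linear program of constant size, so we may take $Y$ rational and compute it in advance.

For $m\in[0,1]$ and $s\in Q_r$, define
\[
U(m,s)=\E\big[\max\{m,Y(s_r),\dots,Y(s_0)\}\big]-\lambda p(s)\in[-2,1].
\]
By (C2) and the definition of a chain,
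\begin{equation}\label{eq:U}
U(m,s)\le m=U(m,\bot),\qquad U(m,s)=\E_{t\sim s}\big[U(\max\{m,Y(s)\},t)\big]\quad(r\ge1).
\end{equation}

\begin{framed}
\noindent\textbf{Algorithm 1.} Input: graphs $G_k,\dots,G_0$ and an integer $N$.

\smallskip\noindent Set $I_k=G_k$. For $r=k,\dots,1$:
\begin{enumerate}
\item Let $m_v^r=\max_{r<j\le k}Y(s_v^j)$, where the $s_v^j\sim\pi_v^j$ are independent, and $m_v^k=0$. Define
\[\phi_v^r(s,t)=\E\big[U(\max\{m_v^r,Y(s)\},t)\big].\]
\item Apply Lemma~\ref{lem:sparsify} to $I_r$, $b=D^r$, $N$ and $\phi^r$, obtaining $H_r$ and $\pi^r$.
\item Set $I_{r-1}=(H_r\cap G_{r-1})\cup(G_{r-1}\setminus G_r)$.
\end{enumerate}
Return a $(1+\eps)$-approximate maximum matching of $I_0$.
\end{framed}

The expectations are finite sums and are computed exactly. The condition $\phi_v^r(\bot,t)\le\phi_v^r(\bot,\bot)$ follows from \eqref{eq:U}.

\subsection{Proof of Lemma~\ref{lem:sparsify}}

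Set
\[
L=\lceil6(K+1)/\eps\rceil,\qquad \eta=1/\lceil170(L+1)/\eps\rceil,\qquad \gamma=\eta/(2|Q|),\qquad R=1/(\gamma\eta).
\]
Let $Q'$ consist of the distributions on $Q$ whose probabilities are multiples of $\eta/|Q|$. Let $\Pi$ be the Euclidean projection onto the probability simplex in $\mathbb R^Q$.

\begin{framed}
\noindent\textbf{Algorithm 2.} The procedure of Lemma~\ref{lem:sparsify}.
\begin{enumerate}
\item Find a maximal $F_1\subseteq I$ with degrees at most $b$. Fail if $|F_1|>3bN$. Let $W$ be the set of vertices of $F_1$-degree $b$.
\item Among the edges of $I$ between $W$ and $V\setminus W$, find a maximal set $F_2$ with degrees at most $Lb$ in $W$ and at most $b$ outside $W$. Let $X\subseteq W$ be the vertices of $F_2$-degree $Lb$. Let $A$ consist of $W\setminus X$ and the vertices outside $W$ of $F_2$-degree $b$.
\item Set $H=F_1\cup F_2$, and $z_v=\bot$ for $v\in A$. For $i=1,\dots,R$:
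\begin{enumerate}
\item Among the edges $uv\in I[A]\setminus H$ for which $z_u,z_v$ are not $\eta$-compatible, find a maximal set $F$ with degrees at most $b$. Add $F$ to $H$.
\item If $|F|>\eta b|A|$, take the sets $S_{e,u},S_{e,v}$ of Lemma~\ref{lem:round} for each $e=uv\in F$, update
\[z_v\gets\Pi\Big(z_v-\frac\gamma b\sum_{e\in F:\,v\in e}\one_{S_{e,v}}\Big)\qquad(v\in A),\]
and return to (a).
\item For $v\in A$, let $s_{v,i}=\top$ if $v$ has $F$-degree $b$, and $s_{v,i}=\hat z_v$ otherwise. Then update $z_v\gets\Pi(z_v+\gamma\phi_v(s_{v,i},\cdot))$.
\end{enumerate}
\item For $v\in A$, let $\pi_v$ be the law of $s_{v,i}$ for uniform $i\in[R]$. Let $\pi_v=\top$ for $v\in X$. All other vertices implicitly have $\pi_v=\bot$.
\end{enumerate}
\end{framed}

Suppose $I$ has matching number at most $N$ after removing at most $bN$ edges. Then $2N$ vertices cover the remaining edges, so $|F_1|\le3bN$ and the procedure does not fail. Whenever it does not fail, $|W|\le6N$, $|F_2|\le6LbN$, and $|A\cup X|\le6(L+1)N$.

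\paragraph{Property 2.} By the maximality of $F_1$ and $F_2$, an edge $uv\in I\setminus H$ has an endpoint in $X$ or both endpoints in $A$. The first case is immediate. In the second, consider any execution of (c). Either an endpoint has $F$-degree $b$, or $z_u,z_v$ are $\eta$-compatible. In both cases $s_{u,i}\approx s_{v,i}$. Using the same $i$ at both endpoints gives the required coupling.

\paragraph{A potential.} Fix rational distributions $(q_v)$ on $Q$. Call an edge $uv$ \emph{bad} if $q_u\not\approx q_v$, and let $\beta(F)$ count the bad edges of $F$. Consider $\sum_{v\in A}\|z_v-q_v\|_2^2$. It lies in $[0,2|A|]$, and projections do not increase it.

In step (b), $q_u(S_{e,u})+q_v(S_{e,v})$ is at most 1 if $e$ is not bad, and at most 2 always. The squared lengths of the steps sum to at most $2\gamma^2|Q||F|/b=\gamma\eta|F|/b$. So the potential changes by at most
\[
-\frac{2\gamma}b\big(\eta|F|-\beta(F)\big)+\frac{\gamma\eta}b|F|.
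\]
Let $z_{v,i}$ be the value of $z_v$ at the start of the $i$th step (c). That step changes the potential by at most
\[
-2\gamma\sum_{v\in A}\big[\phi_v(s_{v,i},q_v)-\phi_v(s_{v,i},z_{v,i})\big]+2\gamma\eta|A|.
\]
The sets $F$ are disjoint. Summing over any prefix of the execution gives
\begin{equation}\label{eq:regret}
\frac{\gamma\eta}b\sum_{\text{updates in (b)}}|F|+2\gamma\sum_i\sum_{v\in A}\big[\phi_v(s_{v,i},q_v)-\phi_v(s_{v,i},z_{v,i})\big]\le4|A|+\frac{2\gamma}b\beta(H).
\end{equation}

\paragraph{Property 1 and running time.} Take $q_v=\top$ for all $v$, so that no edge is bad. Each bracket in \eqref{eq:regret} is at least $-3$, so the updates in (b) use $O(b|A|)$ edges in total. Each uses more than $\eta b|A|$ edges, so there are $O(1)$ of them. The other $R$ sets $F$ have at most $\eta b|A|$ edges each. Hence $|H|=O(bN)$.

The procedure makes $O(1)$ greedy scans of $I$, and $|A|\le2|I|$. The coordinates of $z_v$ are rationals with denominators $O(b)$. The time bound follows.

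\paragraph{Property 3.} Let $(q_v)$ be as in the statement. Vertices outside $A\cup X$ contribute at most 0, by the assumption on $\phi_v$.

If $v\in X$ and $q_v\ne\top$, each of its $Lb$ edges in $F_2$ is bad or leads to a vertex $u\notin W$ with $q_u\ne\bot$. There are at most $bN+KbN$ such edges. So there are at most $(K+1)N/L$ such vertices, and $X$ contributes at most $3(K+1)N/L\le\eps N/2$.

For $A$, divide \eqref{eq:regret} by $2\gamma R$. The average over $i$ of the inner sum is at most $2\eta|A|+\eta N$. Now replace $z_{v,i}$ by $s_{v,i}$. This costs at most $6\eta$ when $s_{v,i}=\hat z_{v,i}$. It costs at most 3 for each of the at most $2\eta|A|$ vertices of $F$-degree $b$. So $A$ contributes at most $14\eta|A|+\eta N\le85(L+1)\eta N\le\eps N/2$. \qed

\section{Approximation Factor of Algorithm 1}\label{sec:approx}

We first show that Algorithm 1 attains the value of its certificate. We then construct a good certificate.

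\begin{lemma}\label{lem:approx}
Suppose $\mu(G_0)\le N$, and $G_r$ and $G_{r-1}$ differ in at most $D^rN/4$ edges for each $r$. Then Algorithm 1 does not fail, and $\mu(G_0)\le\lambda\mu(I_0)+(k+3)\eps N$.
\end{lemma}
\begin{proof}
We have $I_r\subseteq G_r$ and $|G_r\setminus G_0|\le D^rN/2$, so no call fails.

For the analysis we define $H_0$ and $\pi^0$. The Tutte--Berge formula gives a set $S$ with $\mu(I_0)=|S|+\sum_C\lfloor|C|/2\rfloor$, where $C$ ranges over the components of $I_0-S$. At most $3N$ vertices lie in $S$ or in components with an edge. Call $C$ \emph{small} if $|C|\le1/\eps$. Let $H_0$ be the set of edges of $I_0$ inside small components, and let $\sigma=\sum_{C\text{ small}}\lfloor|C|/2\rfloor$. Then $|H_0|\le K_0N$ and $\mu(H_0)\le\sigma$.

Set $x_v=1$ on $S$, $x_v=0$ on small components, and $x_v=1/2$ on the at most $3\eps N$ other components. Then
\[
\sum_vx_v\le\mu(I_0)-\sigma+\tfrac32\eps N.
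\]
Let $\pi_v^0$ be the distribution on $\{0,1\}$ with mean $x_v$. Properties 1 and 2 of Lemma~\ref{lem:sparsify} now hold at level 0 as well, with $b=1$ and $K'=K_0$.

Let $y_v=\E[\max_{0\le j\le k}Y(s_v^j)]$, where the $s_v^j\sim\pi_v^j$ are independent. Consider an edge $uv\in G_0\setminus H_0$, and take the largest $r$ with $uv\in G_r\cap\dots\cap G_0$. The edge is in $I_r$, and it passes to the next level whenever it is kept. So $uv\in I_j\setminus H_j$ for some $j$. Property 2 and (C1) give $y_u+y_v\ge1$. Therefore $\mu(G_0)\le\sigma+\sum_vy_v$.

For $0\le r\le k$ let $\Phi_r=\sum_v\E[U(m_v^r,s_v^r)]$. Then $\Phi_k\le0$ by \eqref{eq:U}, and $\Phi_0=\sum_v(y_v-\lambda x_v)$.

Apply Property 3 at level $r\ge1$ with $q=\pi^{r-1}$. An edge of $H_r$ whose endpoints are incompatible under $q$ is missing from $G_{r-1}$ or belongs to $H_{r-1}$. There are at most $D^rN/4+K_{r-1}D^{r-1}N\le D^rN$ such edges, so the hypothesis holds. By \eqref{eq:U}, the conclusion reads $\Phi_{r-1}-\Phi_r\le\eps N$. Hence $\Phi_0\le k\eps N$. Since $1\le\lambda\le2$,
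\[
\mu(G_0)\le\sigma+\lambda\sum_vx_v+k\eps N\le\lambda\mu(I_0)+(k+3)\eps N.\qedhere
\]
\end{proof}

The next lemma gives $\lambda_k\le2-\Omega(k^{-2/3})$. The other parts of Theorem~\ref{thm:values} are proved in Appendices~\ref{app:walk} and~\ref{app:small}.

\begin{lemma}\label{lem:upper}
If $M$ is an integer with $M^3>12k$, then $\lambda_k\le2-w^2$ for $w=1/(96M)$.
\end{lemma}

\paragraph{The certificate.} We give each state a position $Z(s)\in[-w,1+w]$, and let $Y(s)$ be the point of $[0,1]$ nearest to $Z(s)$. Set $Z(0)=-w$ and $Z(1)=1+w$. For $s$ of depth $r\ge1$, let
\[
a^s(\theta)=\Pr[Z(s_j)<\theta\text{ for all }j<r],\qquad b^s(\theta)=\Pr[Z(s_j)>\theta\text{ for all }j<r].
\]
Let $Z(s)$ be the largest zero in $[-w,1+w]$ of
\[
\Lambda^s(z)=\int_{-w}^{\min\{z,1\}}a^s-\int_{\max\{z,0\}}^{1+w}b^s.
\]
This zero exists because $\Lambda^s$ is continuous and $\Lambda^s(-w)\le0\le\Lambda^s(1+w)$.

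To prove (C1), we show by induction that $s\approx s'$ implies $Z(s)+Z(s')\ge1$. This is clear for bits. For $r\ge1$, couple the two chains so that they are compatible at every depth. By induction, $a^s(\theta)\le b^{s'}(1-\theta)$ and $a^{s'}(1-\theta)\le b^s(\theta)$. Hence $\Lambda^{s'}(1-z)\le-\Lambda^s(z)$. Taking $z=Z(s)$ gives $Z(s')\ge1-Z(s)$.

For (C2) we need three more functions of $s$. For $-w<\theta<1+w$, let
\[
A(\theta)=\Pr\big[s_0=0,\ \max_{j\le r}Z(s_j)\ge\theta\big],\qquad B(\theta)=\Pr\big[s_0=1,\ \min_{j\le r}Z(s_j)\le\theta\big].
\]
For $\theta\in[0,1]$, let $g(\theta)=\int_{-w}^\theta A-\int_0^\theta B$. The function $A$ is nonincreasing, $B$ is nondecreasing, and all three vanish at depth 0.

We suppress $s$ from the notation, and use a bar for the expectation of a quantity at the next state $s_{r-1}$. Then
\[
A(\theta)=\bar A(\theta)+a(\theta)\one[\theta\le Z],\qquad B(\theta)=\bar B(\theta)+b(\theta)\one[\theta\ge Z].
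\]
Since $\Lambda(Z)=0$, we get (the first identity by induction)
\begin{equation}\label{eq:balance}
\int_{-w}^1A=\int_0^{1+w}B,\qquad
g(\theta)-\bar g(\theta)=\begin{cases}\int_{-w}^\theta a&\text{if }\theta\le Z,\\[2pt] \int_\theta^{1+w}b&\text{if }\theta>Z.\end{cases}
\end{equation}
In particular $g\ge\bar g\ge0$.

Divide $[0,1]$ into $4M$ equal open cells. Let $A_j,B_j$ be the averages of $A,B$ over cell $j$, and set
\[
g_j=4M\,g\big(j/(4M)\big),\qquad\Psi_j=2g_j-A_j.
\]
The following claim is the only place where the depth bound is used.

\begin{claim}\label{cl:parabola}
Every state of depth at most $k$ satisfies $\sum_{c=M+1}^{3M}\Psi_c\ge-\frac{4k}{M^2}\big(A(0)+p\big)$.
\end{claim}
\begin{proof}
Let $d_j=A_j-A_{j+1}\ge0$. Since $g_j-g_{j-1}=A_j-B_j$, for $1<j<4M$ we have
\begin{equation}\label{eq:concave}
\Psi_{j+1}-2\Psi_j+\Psi_{j-1}=-d_j-d_{j-1}-2(B_{j+1}-B_j)\le-d_j.
\end{equation}
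Next, for $j<4M$ and positive depth,
\begin{equation}\label{eq:step}
\Psi_j\ge\bar\Psi_j-d_j\one[Z\text{ lies in cell }j].
\end{equation}
Indeed, $g_j\ge\bar g_j$ always. If $Z$ is below the cell, then $A_j=\bar A_j$. If $Z$ is above it, then $A_j-\bar A_j\le g_j-\bar g_j$ by \eqref{eq:balance}. If $Z$ is inside it, then $A_{j+1}=\bar A_{j+1}\le\bar A_j$, so $A_j-\bar A_j\le d_j$.

Let $\kappa=2/M^2$. For integers $M<c\le3M$, define
\[
V_c=\min\Big\{1,\ \min_{1\le j\le4M}\big(\Psi_j+\kappa(j-c)^2\big)\Big\}.
\]
If $V_c=1$, then $V_c\ge\bar V_c$. Otherwise fix a minimizer $j$. Since $\Psi_j\ge-1$, we have $1<j<4M$. By \eqref{eq:step},
\[
V_c\ge\bar V_c-d_j\one[Z\text{ lies in cell }j].
\]
Comparing $j$ with its two neighbors gives
\[
\Psi_{j+1}-\Psi_j+\kappa\big(1+2(j-c)\big)\ge0,\qquad\Psi_{j-1}-\Psi_j+\kappa\big(1-2(j-c)\big)\ge0.
\]
Adding these and using \eqref{eq:concave} gives $d_j\le2\kappa$. Suppose the same $j$ is the minimizer for two integers $c<c'$. Adding the first inequality for $c'$ to the second for $c$ then gives $d_j=0$.

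Since $Z$ lies in at most one cell, at most one $c$ suffers a loss. Hence
\[
\sum_cV_c\ge\sum_c\bar V_c-2\kappa\one[0<Z<1].
\]
Iterate this along the chain. At depth 0 every $V_c$ is zero. At each of the at most $k$ steps, $\Pr[0<Z(s_j)<1]\le A(0)+p$. The claim follows because $\Psi_c\ge V_c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Let $J=\int_0^1A$, so that $\E[\max_jY(s_j)]=p+J$. Suppose (C2) fails for some state, that is, $J>(1-w^2)p$. From \eqref{eq:balance} and $B\le p$,
\[
(1+w)J\le wA(0)+J\le\int_{-w}^0A+J=\int_0^{1+w}B\le(1+w)p.
\]
It follows that $p>0$ and
\[
\int_{-w}^0A\le(w+w^2)p,\qquad A(0)\le(1+w)p,\qquad\int_0^{1+w}(p-B)\le(1+w)w^2p.
\]
Therefore $g(\theta)=\int_{-w}^0A+\int_0^\theta(A-p)+\int_0^\theta(p-B)\le3wp$, and so $g_c\le p/8$ for all $c$.

Also $J\le\frac34A(0)+\frac14A(\frac34)$, which gives $A(\frac34)\ge(1-3w-4w^2)p\ge\frac34p$. Thus $\Psi_c\le-p/2$ for every $c\le3M$. Claim~\ref{cl:parabola} now gives $Mp\le12kp/M^2$, contradicting the choice of $M$.
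\end{proof}

\section{Dynamic Implementation of Algorithm 1}\label{sec:dynamic}

\subsection{Tools}

We use two known deterministic algorithms.

\begin{lemma}[\cite{DP}]\label{lem:static}
For constant $\eps>0$, a $(1+\eps)$-approximate maximum matching of a general graph can be computed in linear time.
\end{lemma}

\begin{lemma}[\cite{GP}; see also \cite{BS15}]\label{lem:lowdeg}
If the degrees of a fully dynamic graph never exceed $d$, a $(1+\eps)$-approximate maximum matching can be maintained in worst-case update time $O(d/\eps^2)$.
\end{lemma}

\subsection{Data Structures \& Setup}

Let $D$ be the least multiple of 8 with $D\ge2\max_rK_r$ and $D^{k+1}\ge\Delta$. Let $G^\tau$ be the graph after update $\tau$. We keep the current graph in a balanced search tree, and we keep a log of the updates.

The work is organized into \emph{tasks}. A task of period $T$ starts a \emph{job} at each time $\tau$ divisible by $T$, and spreads its work evenly over updates $\tau,\dots,\tau+T-1$. Each task has a parent task. The \emph{parent} of a job is the last job of that task to finish before time $\tau$. If the parent task has period $T'$, the parent started at most $2T'$ updates before $\tau$. Jobs that start at times $\tau\le0$ are regarded as having run on the empty graph.

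We also keep a graph $G^*$, the union of the matchings computed by recent jobs.

\subsection{The Update Algorithm}

After logging an update, we advance the following tasks.

\paragraph{Step 1: Snapshots.} Let $P_{\max}$ be the least power of two that is at least $2nD^{k+1}$. For each power of two $P\le P_{\max}$ there is a task of period $P$. Its job lists $G^\tau$ if $|G^\tau|\le8P$, and fails otherwise. It does so by applying the log to its parent's list.

The parent task is the one of period $2P$. If $|G^\tau|\le8P$, the parent saw at most $12P$ edges and did not fail. The task of period $P_{\max}$ is its own parent and never fails.

\paragraph{Step 2: Sparsifiers.} For each power of two $N\le2n$ and each $r\in[k]$ there is a task of period $T_r=D^rN/8$. Its job performs steps 1 and 2 of iteration $r$ of Algorithm 1, with $G_r=G^\tau$. It stores $H_r$, $\pi^r$, and pointers to the forecasts of its ancestors.

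For $r=k$, the parent is the snapshot task with $D^{k+1}N\le P<2D^{k+1}N$. The job fails if $|G^\tau|>3P$. Otherwise its parent saw at most $5P$ edges, and $I_k$ is obtained from the parent's list and the log.

For $r<k$, the parent is the task of level $r+1$ with the same $N$, and $I_r$ is obtained from $H_{r+1}$ and the log. A job also fails if its parent or its call to Algorithm 2 fails.

\paragraph{Step 3: Matchings.} For each $N$ there is a task of level 0 and period $T_0=\lceil\eps N\rceil$, whose parent is the task of level 1. Its job forms $I_0$, computes a matching by Lemma~\ref{lem:static}, and keeps at most $N$ of its edges. If the parent failed, the matching is empty. The job adds this matching to $G^*$, skipping edges no longer in $G$. It then withdraws the matching of the previous job of the same task.

\paragraph{Step 4: The output.} An edge deleted from $G$ is deleted from $G^*$ at once. We run Lemma~\ref{lem:lowdeg} on $G^*$ and output its matching.

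\subsection{Correctness \& Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A snapshot job takes $O(P\log n)$ time. A job of level $r$ handles $O(D^{r+1}N)$ edges, in $O(\log n)$ time each. This includes the changes to $G^*$, whose degrees are $O(\log n)$. Since $T_r=\Omega(D^rN)$, each task costs $O(D\log n)$ per update. There are $O(\log n)$ tasks, so the worst-case update time is $O(D\log^2n)$.

Fix a time $\tau$ with $\mu=\mu(G^\tau)\ge1$, and take the power of two $N\in[2\mu,4\mu)$. The graph $G^*$ contains, apart from deleted edges, the matching of a level-0 job for $N$ that started at a time $\tau_0\ge\tau-2T_0+2\ge\tau-2\eps N$. Let $\tau_1,\dots,\tau_k$ be the starting times of its ancestors, and let $G_r=G^{\tau_r}$.

Then $\tau_{r-1}-\tau_r\le2T_r=D^rN/4$, and $\mu-2\eps N\le\mu(G_0)\le\mu+2\eps N\le N$. Also $|G_k|\le2N\Delta+D^kN\le3D^{k+1}N$, so the level-$k$ job passes its size test. These jobs therefore carry out Algorithm 1 on an input to which Lemma~\ref{lem:approx} applies. Hence
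\[
\mu(G^*)\ge\frac{\mu(G_0)-(k+3)\eps N}{\lambda(1+\eps)}-2\eps N\ge\Big(\frac1{\lambda_k}-O(k\eps)\Big)\mu,
\]
where the hidden constant is absolute. The output is within a factor $1+\eps$ of $\mu(G^*)$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Optimality among Tape Algorithms}\label{sec:lower}

A \emph{tape algorithm} stores edges as records, one per cell, on tapes with $\polylog n$ heads in total. When an edge is inserted, its record appears under a designated head. A \emph{step} moves a head by one cell, or copies the record under one head to the cell under another. Only steps count as time. All other computation and memory are free, so the algorithm knows the whole graph and where every record is. It \emph{maintains} a matching if, after each update, $n\polylog n$ further steps would suffice to visit a record of every edge of that matching.

Our algorithm fits this model. A job only copies a subset of its parent's output and of a recent part of the log. So each task needs $O(1)$ tapes, reused cyclically, and $O(1)$ heads, one of which follows the end of the log. In place of Step 4, we output the largest of the last completed level-0 matchings, restricted to the current graph. This proves the upper bound in Theorem~\ref{thm:lower}.

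For the lower bound we use the dual of Definition~\ref{def:cert}, which is a blueprint in the style of \cite{AJX1}. We prove it in Appendix~\ref{app:dual}. For $c=(c_k,\dots,c_1)$, write $c_{>r}=(c_k,\dots,c_{r+1})$.

\begin{lemma}\label{lem:dual}
For every $0<\lambda<\lambda_k$ there are an integer $C$, a left and a right finite list of functions $f:\Z_C^k\to\{0,1\}$, and a matching $\cM$ between left and right pairs $(f,c)$ with $c\in\Z_C^k$, such that:
\begin{enumerate}
\item Each edge $((f,c),(f',c'))\in\cM$ has a \emph{depth} $r\in\{0,\dots,k\}$ with $f(c_{>r},z)+f'(c'_{>r},z)\ge1$ for all $z\in\Z_C^r$.
\item The number of pairs $(f,c)$ with $f(c)=1$, over both sides, is less than $|\cM|/\lambda$.
\end{enumerate}
Repeated entries of a list count as distinct.
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:lower}]
Fix $\lambda<\lambda_k$, the objects of Lemma~\ref{lem:dual}, and a small constant $\eta>0$. Let $D\to\infty$.

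\emph{Vertices.} Take a prime $q=\Theta(\log D)$ such that there are at least $D^k$ polynomials of degree at most $\eta q/C$ over $\mathbb F_q$. Let $u_1,\dots,u_{D^k}$ be the indicator vectors of the graphs of $D^k$ such polynomials, viewed in $\Z_{Cq}^{q\times q}$. For $\xi$ in this group, let $\chi_j(\xi)=\lfloor\langle u_j,\xi\rangle/q\rfloor\in\Z_C$, where the inner product is taken in $\{0,\dots,Cq-1\}$.

Let $0\le h<C$. Adding $hu_j$ to $\xi$ increases $\chi_j$ by $h$. Adding $hu_{j'}$ with $j'\ne j$ increases the inner product by at most $\eta q$. So it leaves $\chi_j$ unchanged, unless $\langle u_j,\xi\rangle\bmod q\ge(1-\eta)q$. Call such $\xi$ \emph{$j$-bad}. At most an $\eta$ fraction of all $\xi$ are $j$-bad.

Let $\Omega$ be the set of tuples $\omega=(\omega_{r,i})_{1\le i\le r\le k}$ of elements of $\Z_{Cq}^{q\times q}$. The vertices are the pairs $(f,\omega)$, with $f$ in either list. Thus $n=\Theta(|\Omega|)$ and $\log n=\polylog D$. Given indices $j_r\in[D^r]$ for $r\in[k]$, define the color $c(\omega)\in\Z_C^k$ by
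\[
c_i(\omega)=\sum_{r\ge i}\chi_{j_r}(\omega_{r,i}).
\]
All colors are equally frequent, and $c_{>r}(\omega)$ depends only on the indices $j_k,\dots,j_{r+1}$.

\emph{Edges.} Given $j_k,\dots,j_{r+1}$, we define a batch $E_r$. Take each edge $((f,c),(f',c'))\in\cM$ of depth $r$, each $\omega$ with $c_{>r}(\omega)=c_{>r}$, and each \emph{index} $j\in[D^r]$. Let $h_i=(c'_i-c_i)\bmod C$. Obtain $\omega'$ from $\omega$ by adding $h_iu_{j_i}$ to $\omega_{i,i}$ for all $i>r$, and $h_iu_j$ to $\omega_{r,i}$ for all $i\le r$. Put the edge between $(f,\omega)$ and $(f',\omega')$ in $E_r$.

We omit edges that are already in the graph. If an edge arises several times, we keep one of its descriptions. Then $|E_r|=O(nD^r)$, and we may take $\Delta=\Theta(D^k)$.

\emph{Updates.} The procedure $\textsc{Run}(r)$ first inserts $E_r$. If $r\ge1$, it then performs $D$ \emph{$r$-trials}, each of which draws a fresh uniform $j_r\in[D^r]$ and calls $\textsc{Run}(r-1)$. Finally it deletes $E_r$. The update sequence is $\textsc{Run}(k)$, and it has length $O(nD^k)$. We inspect a uniformly random call of $\textsc{Run}(0)$, just after its insertions.

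At that moment, each edge $((f,c),(f',c'))\in\cM$ of depth $r$ gives a perfect matching between the vertices $(f,\omega)$ of color $c$ and the vertices $(f',\omega')$ of color $c'$. It uses the edges of index $j_r$, where $j_0=1$. So $\mu(G)\ge\mu_0:=|\cM||\Omega|/C^k$.

Let $S$ contain each vertex $(f,\omega)$ for which $f(c(\omega))=1$ or some $\omega_{r,i}$ is $j_r$-bad. Then $|S|\le\mu_0/\lambda+k^2\eta n$. By the first property in Lemma~\ref{lem:dual}, $S$ covers $E_0$. It also covers every edge of $E_r$ with index $j\ne j_r$. Indeed, unless the left endpoint is in $S$, the endpoints have colors $(c_{>r},z)$ and $(c'_{>r},z)$ for the same $z$.

\emph{Few uncovered edges are within reach.} Suppose the expected amortized update time is $T=\Delta^x\polylog n$. Since $x<1/k$, we have $T\le D^{1-\delta}$ for a constant $\delta>0$ and large $D$. There are $D^{k-r+1}$ $r$-trials. So the one containing the inspection takes $O(nD^{r-1}T)$ steps in expectation. By Markov's inequality, with probability $1-o(1)$ it takes at most $nD^{r-1}T\log n$ steps, simultaneously for all $r\in[k]$.

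In that event, every output edge from $E_r$ had a record within distance $nD^{r-1}T\polylog n$ of a head when this $r$-trial began. The edges of $E_r$ with such a record form a set of size $nD^{r-1}T\polylog n=o(nD^r)$, and this set is independent of $j_r$. In expectation, only $o(n)$ of them have index $j_r$.

Thus the expected size of the output is at most $\mu_0/\lambda+k^2\eta n+o(n)$. The ratio $n/\mu_0$ is a constant independent of $\eta$ and $D$. By averaging, the same bound holds for some fixed update sequence and inspection time. Taking $\eta$ small and $\lambda$ close to $\lambda_k$ proves the theorem.
\end{proof}

The last part of the proof uses only that $o(nD^r)$ edges of $E_r$ are selected before $j_r$ is drawn. A $k$-level HEDCS of constant degree, built with one level for each of $E_k,\dots,E_1$, is such a selection. This gives the comparison with \cite{BK22} stated in the introduction.

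\appendix

\section{A Lower Bound on $\lambda_k$}\label{app:walk}

\begin{lemma}
If $m\ge2$ is an integer and $k\ge48m^3$, then $\lambda_k\ge2-16/m^2$.
\end{lemma}
\begin{proof}
\emph{The walk.} Let $y_i=i$ for $0\le i\le m$, and $y_i=m(1+1/m)^{i-m}$ for $i\ge m$. Let $\ell$ be the largest index with $y_\ell\le m^2$, so that $y_\ell\ge m^2/2$. Put $x_{\pm i}=\pm y_i/y_\ell$, and $d_i=x_{i+1}-x_i$ for $0\le i<\ell$. The gaps are equal up to $i=m$. After that they grow by the factor $1+1/m$, and $x_i\ge1/m$. Hence
\begin{equation}\label{eq:gaps}
d_0\le2/m^2,\qquad d_i\le(1+x_{i+1})d_{i-1},\qquad\sum_i1/d_i\le m^2(2m+1)\le3m^3.
\end{equation}

Consider the nearest-neighbor walk on $\{-\ell,\dots,\ell\}$, absorbed at both ends, that makes $x$ a martingale. It is symmetric under $i\mapsto-i$. Start it at $-\ell+1$. It is absorbed at $\ell$ with probability $p=d_{\ell-1}/2$, and it visits 0 with probability $2p$.

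View the expected absorption time as an even, piecewise linear function of the starting value $x$. At each interior point, its slope drops by the sum of the reciprocals of the two adjacent gaps. So its initial slope is at most $2\sum_i1/d_i$, and our walk has expected duration at most $12m^3p$.

\emph{The states.} Suppose absorption from $i$ within $t$ steps is possible. Define $\sigma(t,i)\in\cS_t$ as follows. Let $\sigma(0,-\ell)=0$ and $\sigma(0,\ell)=1$. For $t\ge1$, let $\sigma(t,i)$ be the law of $\sigma(t-1,i')$, where $i'$ is the next position conditioned on absorption within $t$ steps. Coupling a walk with its mirror image shows that $\sigma(t,i)\approx\sigma(t,-i)$.

An \emph{outcome} is a number $r\in[k]$ together with an $r$-step path from $-\ell+1$ that ends absorbed. Its weight is the probability of the path. Let $W_i$ be the total weight of the outcomes whose highest position is $i$.

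Fix a certificate $Y$ of value $\lambda$. The \emph{score} of an outcome is the largest value of $Y(\sigma(t,i))$ along it, where $t$ counts the remaining steps. Apply (C2) to each $\sigma(r,-\ell+1)$, multiply by the probability of absorption within $r$ steps, and sum. This shows that the weighted sum of all scores is at most $\lambda W_\ell$.

\emph{Pairing.} Let $|i|<\ell$. The outcomes whose highest position is $i$, first reached with $t$ steps remaining, have weight $h_i(t)q_i(t)$. Here $h_i(t)$ is the probability of reaching $i$ within $k-t$ steps. The factor $q_i(t)$ is the probability that the walk from $i$ is absorbed within $t$ steps without visiting $i+1$.

Let $0<i<\ell$. Clearly $h_i(t)\le h_{-i}(t)$. By optional stopping and \eqref{eq:gaps},
\[
q_i(\infty)=\frac{d_i}{1+x_{i+1}}\le\frac{d_{i-1}}{1-x_{i-1}}=q_{-i}(\infty).
\]
Splitting a path at its last step from $-i+1$ to $-i$ gives $q_i(t)=\sum_{t'\le t}\nu(t')q_{-i}(t-t')$, with weights $\nu\ge0$ that do not depend on $t$. Letting $t\to\infty$ shows $\sum\nu\le1$. Hence $q_i(t)\le q_{-i}(t)$.

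We can therefore pair the weight with highest position $i$ to weight with highest position $-i$ and the same $t$. By (C1), paired scores sum to at least 1. Outcomes absorbed at $\ell$ have score 1. Reflecting a path after its first visit to 0 shows that $W_\ell=\sum_{0\le i<\ell}W_i$. So
\[
\lambda W_\ell\ge W_\ell+\sum_{0<i<\ell}W_i=2W_\ell-W_0.
\]
Finally, $W_0\le k\cdot2p\cdot d_0\le4kp/m^2$. By Markov's inequality, $W_\ell\ge\frac k2(p-24m^3p/k)\ge kp/4$. Hence $\lambda\ge2-16/m^2$.
\end{proof}

\section{The Values of $\lambda_1$ and $\lambda_2$}\label{app:small}

Let $\sigma_u$ be the state of depth 1 with odds $u=p/(1-p)\in[0,\infty]$. Then $\sigma_u\approx\sigma_{u'}$ exactly when $u'\ge1/u$. Set $Y(0)=0$ and $Y(1)=1$. For the value $1+\rho$, condition (C2) at depth 1 says $Y(\sigma_u)\le\rho u$.

\paragraph{Depth 1.} Since $\sigma_1\approx\sigma_1$, we need $\rho\ge1/2$. The choice $Y(\sigma_u)=\min\{1,u/2\}$ attains this, because $u+1/u\ge2$. So $\lambda_1=3/2$.

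\paragraph{Depth 2, lower bound.} Fix a rational $u>0$. Let $s$ mix $\sigma_u$ and $\bot$ in the ratio $(1+u):1$. Let $s'$ mix $\sigma_{1/u}$ and $\top$ in the same ratio. Then $s\approx s'$, and $Y(\sigma_u)\ge1-\rho/u$. Condition (C2) for $s$ and $s'$ gives
\[
(1-\rho/u)+Y(s)\le\rho u,\qquad uY(s')\le2\rho.
\]
With $Y(s)+Y(s')\ge1$ we get $\rho\ge2/(u+3/u)$. Letting $u\to\sqrt3$ gives $\rho\ge1/\sqrt3$.

\paragraph{Depth 2, upper bound.} Let $\rho=1/\sqrt3$ and write $x_+=\max\{x,0\}$. Define
\[
t(a)=a-\rho a^2+\tfrac{3\rho}4(a-\rho)_+^2\quad(0\le a\le1/\rho),\qquad t(a)=\rho\quad(a\ge1/\rho).
\]
This function is continuous and nondecreasing, and $t(a)\le a$. We claim that
\begin{equation}\label{eq:t}
t(a)+t(b)\le\rho(1+ab)\qquad\text{for all }a,b\ge0.
\end{equation}
If $a\ge1/\rho$, this follows from $t(b)\le b\le\rho ab$, and the case $b\ge1/\rho$ is symmetric. Otherwise write $a=\rho+x$ and $b=\rho+y$. The right side minus the left side is $\rho\big(x^2+xy+y^2-\frac34x_+^2-\frac34y_+^2\big)$. This is clearly nonnegative if $x,y\ge0$. In the other cases, use $x^2+xy+y^2\ge\frac34\max\{x^2,y^2\}$.

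Let $h(u)=u\,t(1/u)$. On $[0,\rho]$, $[\rho,1/\rho]$ and $[1/\rho,\infty]$, it equals $\rho u$, $\frac12+\frac\rho4(u-\frac1u)$ and $1-\frac\rho u$ respectively. So $h$ increases continuously from 0 to 1, and $h(u)+h(1/u)=1$. Set $Y(\sigma_u)=h(u)$. This satisfies (C1) and (C2) at depth 1.

With $u=p/(1-p)$, let $\psi(m,p)=(1-p)\max\{m,h(u)\}-\rho p$. It is nonincreasing in $p$, because $(1-p)h(u)-\rho p=-p(\rho-t(1/u))$. For $s\in\cS_2$, let $Y(s)$ be the largest $m\in[0,1]$ with $\E[\psi(m,p(s_1))]\le0$. The value $m=0$ qualifies, and (C2) holds by definition.

It remains to check (C1). For $z\ge u>0$, inequality \eqref{eq:t} gives
\[
h(z)+zu\,(1-h(u))=z\big(t(1/z)+t(u)\big)\le\rho(z+u).
\]
Together with the symmetric case, this gives, for all $z,u>0$,
\[
\max\{h(z),h(u)\}+zu\max\{1-h(z),1-h(u)\}\le\rho(z+u).
\]
Multiplying by $1-p$ gives $\psi(m,p)+z\,\psi(1-m,1-p)\le0$ for $m=h(z)$. By continuity this holds for all $p\in[0,1]$.

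Suppose $s\approx s'$ and $Y(s)+Y(s')<1$. Pick $m$ strictly between $Y(s)$ and $1-Y(s')$. Then $\E[\psi(m,p(s_1))]$ and $\E[\psi(1-m,p(s'_1))]$ are both positive. But there is a coupling with $p(s'_1)\ge1-p(s_1)$, which contradicts the last inequality. Hence $\lambda_2=1+1/\sqrt3$.

\section{Missing Proofs}\label{app:dual}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Suppose the conclusion fails for every $C$. We construct a certificate of value $\lambda$, contradicting $\lambda<\lambda_k$.

\emph{A certificate for functions.} Fix $C$. Consider all pairs $(f,c)$, and join two pairs if they satisfy the first condition of the lemma for some $r$. Given positive integers $w_f$, list each $f$ exactly $w_f$ times on both sides. By assumption and König's theorem, the resulting bipartite graph has a vertex cover of size at most $2\lambda\sum_{f,c}w_ff(c)$.

Let $y(f,c)$ be the fraction of the $2w_f$ copies of $(f,c)$ in this cover. The $y$-values of joined pairs sum to at least 1, and $\sum_{f,c}w_f(y(f,c)-\lambda f(c))\le0$. By compactness and the minimax theorem, a single fractional cover $y$ with values in $[0,1]$ satisfies $\E_c[y(f,c)]\le\lambda\E_c[f(c)]$ for every $f$.

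For $g:\Z_C^r\to\{0,1\}$, let $Y'(g)$ be the least $y(f,c)$ with $f(c_{>r},\cdot)=g$. Then $Y'(g)+Y'(g')\ge1$ whenever $g+g'\ge1$ pointwise. Taking for $f$ the function that ignores its first $k-r$ arguments and applies $g$, we also get
\begin{equation}\label{eq:functions}
\E_c\Big[\max_{j\le r}Y'(g(c_{>j},\cdot))\Big]\le\lambda\E_c[g(c)].
\end{equation}

\emph{From functions to states.} Each $g$ determines a state $[g]\in\cS_r$. At depth 0 it is the value of $g$. Otherwise it is the law of $[g(c_r,\cdot)]$ for uniform $c_r$. By induction, the functions with a given state form one orbit under the automorphisms of the rooted $C$-ary tree with leaves $\Z_C^r$. Let $Y_C(s)$ be the mean of $Y'$ over the orbit of $s$, if $s$ has one.

Two compatible states that have orbits have representatives with $g+g'\ge1$. This follows by induction, since by Birkhoff's theorem a coupling of two uniform distributions on $\Z_C$ contains a permutation in its support. Applying the same random automorphism to $g$ and $g'$ proves (C1) for $Y_C$.

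For (C2), draw $g$ uniformly from the orbit of $s$, and draw $c$ uniformly. The states $[g(c_{>j},\cdot)]$ form the chain from $s$. Applying an automorphism of the subtree at $c_{>j}$ to both $g$ and $c$ preserves their joint law and the chain. So, conditioned on the whole chain, $g(c_{>j},\cdot)$ is uniform in its orbit. Now \eqref{eq:functions} and Jensen's inequality give (C2).

Every state has an orbit for $C=i!$ once $i$ is large. There are countably many states, so $Y_{i!}$ converges pointwise along a subsequence. Each condition involves finitely many states, so the limit is a certificate of value $\lambda$.
\end{proof}

\end{document}
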